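\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thrm}{Theorem}
\newtheorem*{thrmA}{Theorem A}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rmk}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\vF}{\mathbf{F}}
\newcommand{\vf}{\mathbf{f}}
\newcommand{\vg}{\mathbf{g}}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}

\title[A criterion for exponential Riesz bases]{A criterion for Riesz bases of complex exponentials on a finite union of intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

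\begin{abstract}
We describe all sets of complex frequencies that give an exponential Riesz basis on a finite union of intervals, and solve the corresponding interpolation problem in $L^p$, $1<p<\infty$. For two intervals the criterion involves one generating function and two scalar Muckenhoupt weights. We also show that for every pair of intervals the sufficient conditions of Belov and Mironov miss some real bases, and we find the exact size of the ``extra point'' effect for $n$ intervals.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Exponential systems}
Given a bounded set $E\subset\R$, we ask for which $\La\subset\C$ the normalized exponentials $e^{i\la t}/\|e^{i\la t}\|$, $\la\in\La$, form a \emph{Riesz basis} in $L^2(E)$, that is, an isomorphic image of an orthonormal basis.

For an interval the answer was found by Pavlov \cite{Pav} when $\La$ lies in a horizontal strip, by Nikol'skii \cite{Nik} when it lies in a half-plane, and by Minkin \cite{Min} in general. It consists of a Carleson condition on $\La$ and of growth and Muckenhoupt conditions on the canonical product. Lyubarskii and Seip \cite{LS} extended it to $L^p$.

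For several intervals most of the work concerns existence. Bases were constructed by Seip \cite{Seip} for two intervals, by Lyubarskii and Spitkovsky \cite{LSp} for any finite union, and by Kozma and Nitzan \cite{KN} for any finite union with $\La$ real. The problem is known to be related to Wiener--Hopf operators \cite{LSp,AvBM}, and to vector exponentials, whose theory for frequencies in a half-plane leads to matrix weights \cite{AI,TV}. The closest work to ours is that of Belov and Mironov \cite{BM}. For two intervals and arbitrary complex $\La$ they obtained sufficient conditions, and weaker necessary ones. A recent account of the problem is given in the introduction of \cite{ABM}.

Here we obtain conditions that are both necessary and sufficient. They hold for any number of intervals and all $1<p<\infty$, with no restriction on the location of $\La$.

\subsection{Paley--Wiener spaces}
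Let
$$E=I_1\cup\dots\cup I_n,\qquad I_j=[a_j,b_j],\qquad a_1<b_1<a_2<\dots<b_n,$$
and let $E^g=I_1+\dots+I_n=[\alpha,\beta]$ be the glued interval. We write $z=x+iy$. For a compact $K\subset\R$ put $h_K(y)=\max_{t\in K}(-ty)$. An entire function of exponential type \emph{has diagram} $K$, where $K$ is an interval, if its indicator is $h_K(\sin\theta)$.

Fix $1<p<\infty$. The space $PW^p_E$ consists of the functions in $L^p(\R)$ with spectrum in $E$, and $PW_E=PW_E^2$.

\begin{definition}
A set $\La\subset\C$ is \emph{complete interpolating} for $PW^p_E$ if, whenever
\begin{equation}\label{data}
\sum_{\la\in\La}|c_\la|^p(1+|\Im\la|)e^{-ph_E(\Im\la)}<\infty,
\end{equation}
exactly one $f\in PW_E^p$ satisfies $f(\la)=c_\la$ for all $\la\in\La$.
\end{definition}

For $p=2$ this is the dual form of the Riesz basis property. The next notion is taken from \cite{BM}.

\begin{definition}
A \emph{generating function} for $\La$ is a function $F\in PW^p_E+zPW^p_E$ that vanishes on $\La$.
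\end{definition}

Every $F\in PW^p_E+zPW^p_E$ is uniquely a sum $F^1+\dots+F^n$ with $F^j\in PW^p_{I_j}+zPW^p_{I_j}$. The bold letter $\vF$ denotes the column $(F^1,\dots,F^n)$. For $n=2$ we write $\vF=(F^-,F^+)$, $I=[b_1,a_2]$ and $J=[a_1,b_2]$.

\begin{definition}
We call $\La$ a \emph{Carleson sequence} if its part in each horizontal half-plane is interpolating for $H^\infty$ of that half-plane.
\end{definition}

By \cite[Section 2]{LS}, this means that
$$\sup_{\la\in\La}\sum_{\mu\in\La\setminus\{\la\}}\frac{(1+|\Im\la|)(1+|\Im\mu|)}{|\la-\mu|^2}<\infty.$$
For $\La$ in a horizontal strip it is just separation.

For $z\notin\La$ and $\xi\in\C^n$ put $\Sigma\xi=\xi_1+\dots+\xi_n$ and
$$d(z)=d_\La(z)=\min\Big\{1,\frac{\dist(z,\La)}{1+|y|}\Big\},\qquad
\|\xi\|_z^2=\sum_{j=1}^n|\xi_j|^2e^{-2h_{I_j}(y)}+\frac{|\Sigma\xi|^2}{d(z)^2}e^{-2h_E(y)}.$$
Finally, $\av{N}_z$ is the average of a function $N$ over the real interval $[x-|y|,x+|y|]$. Thus a weight $W$ belongs to the Muckenhoupt class $A_p$ if $\sup_z\av{W}_z\av{W^{-1/(p-1)}}_z^{p-1}<\infty$.

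\subsection{Main results}
Let $k^K_t$ be the reproducing kernel of $PW_K$. The main theorem of Belov and Mironov reads as follows.

\begin{thrmA}[{\cite[Theorem 1]{BM}}]
Let $n=p=2$, and let $F$ be a generating function for $\La$ with remaining zeros $T$. Then $\La$ is complete interpolating for $PW_E$ provided that
\begin{enumerate}[(i)]
\item $\La\cup T$ is complete interpolating for $PW_J$,
\item $T$ is complete interpolating for $PW_I$,
\item $\inf_{t\in T}|F^+(t)/F'(t)|\,\|k^J_t\|\,\|k^I_{\bar t}\|>0$.
\end{enumerate}
\end{thrmA}

Our first result is a criterion in terms of the same function $F$.

\begin{thrm}\label{two}
Let $n=2$ and $1<p<\infty$. A set $\La\subset\C$ is complete interpolating for $PW_E^p$ if and only if
\begin{enumerate}[(a)]
\item $\La$ is a Carleson sequence,
\item $\La$ is the zero set of an entire function $S$ of exponential type with simple zeros and diagram $E^g$,
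\end{enumerate}
and there is a generating function $F$ such that $N(z)=\|\vF(z)\|_z$ satisfies
\begin{enumerate}[(a),start=3]
\item $N^p\in A_p$ and $\big(|S|/(dN)\big)^p\in A_p$ on $\R$,
\item $N(z)\gtrsim\av{N}_z$ for $z\notin\R\cup\La$.
\end{enumerate}
In this case (c) and (d) hold for every nonzero generating function.
\end{thrm}

On the real line $N^2=|F^-|^2+|F^+|^2+|F/d|^2$. The function $S$ is unique up to a constant factor. The two conditions in (c) replace (i) and (ii), see \eqref{FN} below. At a point $t\in T$, condition (d) is a lower bound for $|F^+(t)|=|F^-(t)|$, so it replaces (iii).

\begin{rmk}
Condition (d) cannot be dropped. If $E=[-\frac{3\pi}2,-\frac\pi2]\cup[\frac\pi2,\frac{3\pi}2]$, $\La=\Z$ and $F=S=\sin\pi z$, then (a)--(c) hold, but $\Z$ is not a uniqueness set for $PW_E$. Unlike $S$, generating functions are not given by a closed formula. However, the size of $|S|/d$ alone cannot decide the question, since moving one point may destroy the basis property \cite[Remark 2]{BM}.
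\end{rmk}

For $n$ intervals we use $n-1$ generating functions $F_1,\dots,F_{n-1}$. Put
\begin{equation}\label{Nk}
N_k(z)=\min_{c_1,\dots,c_{k-1}\in\C}\Big\|\vF_k(z)-\sum_{j<k}c_j\vF_j(z)\Big\|_z\quad(k<n),\qquad
N_n=\frac{|S|}{d\,N_1\cdots N_{n-1}}\ \text{ on }\R.
\end{equation}

\begin{thrm}\label{main}
Let $n\ge1$ and $1<p<\infty$. A set $\La\subset\C$ is complete interpolating for $PW^p_E$ if and only if (a) and (b) hold and there are generating functions $F_1,\dots,F_{n-1}$ such that
\begin{enumerate}[(a),start=3]
\item $N_k^p\in A_p$ on $\R$ for $1\le k\le n$,
\item $N_k(z)\gtrsim\av{N_k}_z$ for $z\notin\R\cup\La$ and $1\le k<n$.
\end{enumerate}
In this case the generating functions form a space of dimension $n$, any $n-1$ linearly independent ones satisfy (c) and (d), and $\det(\vF_1,\dots,\vF_n)$ is a nonzero constant multiple of $S$ for every basis $F_1,\dots,F_n$.
\end{thrm}

Theorem \ref{two} is the case $n=2$. The case $n=1$ is the theorem of \cite{Min,LS}.

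We now return to Theorem A. Let $\La$ be complete interpolating and let $F$ have diagram $J$. It is proved in \cite[Theorems 3--5]{BM} that (iii) holds and that the systems of kernels in (i) and (ii) are complete and minimal. We show that the only possible obstruction to (i) and (ii) is the Carleson condition.

\begin{thrm}\label{conv}
Let $n=p=2$, let $\La$ be complete interpolating for $PW_E$, and let $F$ be a generating function with diagram $J$. Suppose that the zeros $T$ of $F/S$ are simple. If $T$ is a Carleson sequence, then (ii) holds. If $T\cap\La=\emptyset$ and $\La\cup T$ is a Carleson sequence, then (i) holds as well.
\end{thrm}

This obstruction does occur, and it cannot always be avoided by a good choice of $F$.

\begin{thrm}\label{counter}
For every union $E$ of two disjoint closed intervals there is a real complete interpolating sequence for $PW_E$ such that no generating function satisfies (i) and none satisfies (ii).
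\end{thrm}

Our last result compares $E$ with $E^g$. For $n=2$ the two bounds are \cite[Theorem 2]{BM}, where their sharpness is shown for one particular set. For $n\ge3$ they differ from each other.

\begin{thrm}\label{extra}
Let $\La$ be complete interpolating for $PW_E$.
\begin{enumerate}[(1)]
\item Adding any $\lfloor n/2\rfloor$ new points to $\La$ gives a uniqueness set for $PW_{E^g}$.
\item Removing any $n-1$ points from $\La$ leaves a minimal exponential system in $L^2(E^g)$.
\end{enumerate}
For every $E$ with $n\ge2$, neither number can be lowered.
\end{thrm}

The proof of Theorem \ref{main} draws on several known ideas. The passage to a Toeplitz problem follows the one-interval theory \cite{HNP,Min}. The necessity part adapts Simonenko's factorization argument (see \cite{LitSp}). For $p=2$, estimates of the type \eqref{point} appear in \cite{TV}, and the determinant of two generating functions appears in \cite{BM}. The use of corona data to reduce a matrix symbol to scalar ones is taken from the work of C\^amara, Diogo, Rodman and Spitkovsky \cite{CDR,CRS}.

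\subsection*{Organization of the paper and notations}
Section 2 restates the problem in Hardy spaces. Section 3 contains the necessity part of Theorem \ref{main}, Theorem \ref{conv}, and the bounds in Theorem \ref{extra}. Sufficiency is proved in Section 4, which depends only on Section 2. Section 5 contains the examples for Theorems \ref{counter} and \ref{extra}.

Constants in $\lesssim$, $\gtrsim$, $\asymp$ may depend on $E$, $p$, $\La$ and the chosen generating functions. By $H^p_\pm$ we denote the scalar or vector Hardy spaces of $\C_\pm$, and by $P_\pm$ the Riesz projections. We put $\Pi_\pm=\{\pm y>-1/2\}$ and $\Pi=\Pi_+\cap\Pi_-$. The space $H^p(\Pi)$ consists of the analytic functions in $\Pi$ with bounded $L^p$ norms on horizontal lines.

\section{Preliminary results}

We use the standard theory of the Hardy, Smirnov and Cartwright classes \cite{Gar,Lev}. In particular, a function of bounded type in $\C_+$ that is analytic and zero-free in $\overline{\C_+}$ is an outer function times $e^{i\tau z}$, $\tau\in\R$. By Krein's theorem, an entire function is of bounded type in both half-planes if and only if it belongs to the Cartwright class.

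By \cite{HMW}, $P_+$ is bounded in $L^p(N^p\,dx)$ if and only if $N^p\in A_p$. In that case $\log N\in BMO$, $N^{-p'}\in A_{p'}$, and
\begin{equation}\label{tail}
\int_\R\frac{N(x+t)^p}{1+|t|^p}\,dt\lesssim\av{N}_{x+i}^p,\qquad x\in\R.
\end{equation}

Put $D_+=\diag(e^{ia_jz})$ and $D_-=\diag(e^{ib_jz})$. Then
\begin{equation}\label{PW}
\{\vf:\ f\in PW_E^p\}=D_+H^p_+\cap D_-H^p_-.
\end{equation}
By the Plancherel--P\'olya inequality, for such $\vf$ the function $D_\pm^{-1}\vf$ lies in $H^p$ of every half-plane $\{\pm y>s\}$, with norm at most $C_s\|f\|_p$.

\begin{lem}\label{carl}
A complete interpolating sequence for $PW^p_E$ is a Carleson sequence.
\end{lem}

\begin{proof}
By the closed graph theorem the solution depends boundedly on the data. Fix $s\in\R$ and let $\la\in\La$, $\Im\la>s$. Taking data supported at $\la$, we get a function $g=e^{-ia_1z}f$ of norm $\lesssim1$ in $H^p(\{y>s-1\})$ that vanishes on $\La\setminus\{\la\}$ and has $|g(\la)|=(1+|\Im\la|)^{-1/p}$. Divide $g$ by the Blaschke product with zeros $(\La\setminus\{\la\})\cap\{y>s\}$. The pointwise estimate in $H^p$ shows that this product has modulus $\gtrsim1$ at $\la$. So $\La\cap\{y>s\}$ is interpolating in $\{y>s-1\}$, and hence in $\{y>s\}$. Lower half-planes are treated in the same way.
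\end{proof}

In the rest of this section $\La$ is a Carleson sequence. By the Shapiro--Shields theorem, for a horizontal half-plane $\Omega$ the traces of $H^p(\Omega)$ on $\La\cap\Omega$ are exactly the sequences with $\sum|c_\la|^p\dist(\la,\partial\Omega)<\infty$.

Let $B_\pm$ be the Blaschke product of the half-plane $\{\pm y>-1\}$ whose zeros are the points of $\La$ in it. The modulus of an interpolating Blaschke product is comparable to the pseudohyperbolic distance to its zeros. Therefore
\begin{equation}\label{Bd}
|B_\pm(z)|\asymp d(z),\qquad z\in\Pi_\pm.
\end{equation}
For the same reason, the Blaschke product of $\Pi_\pm$ with zeros $\La\cap\Pi_\pm$ has modulus $\asymp d$ in $\C_\pm$. Hence $g/B_\pm\in H^p_\pm$ whenever $g\in H^p(\Pi_\pm)$ vanishes on $\La\cap\Pi_\pm$. Also, if $g$ is analytic in $\Pi$ and vanishes on $\La\cap\Pi$, then by the Schwarz lemma
\begin{equation}\label{Schwarz}
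|g(x)|/d(x)\lesssim\max_{|z-x|\le1/4}|g(z)|,\qquad x\in\R\setminus\La.
\end{equation}
If moreover $g\in H^p(\Pi)$, then $g/d\in L^p(\R)$ by subharmonicity.

Define matrix functions $L_\pm$ by
\begin{align*}
L_+(z)\xi&=\big(e^{-ia_1z}\,\Sigma\xi/B_+(z),\ e^{-ia_2z}\xi_2,\ \dots,\ e^{-ia_nz}\xi_n\big),\\
L_-(z)\xi&=\big(e^{-ib_1z}\xi_1,\ \dots,\ e^{-ib_{n-1}z}\xi_{n-1},\ e^{-ib_nz}\,\Sigma\xi/B_-(z)\big).
\end{align*}
Then $\det L_+=e^{-i\alpha z}/B_+$ and $\det L_-=e^{-i\beta z}/B_-$. The functions $e^{i(a_j-a_1)z}$ are bounded in $\Pi_+$, and the functions $e^{i(b_j-b_n)z}$ are bounded in $\Pi_-$. This gives three properties.
\begin{enumerate}[(L1)]
\item If $D_\pm^{-1}\vf\in H^p(\Pi_\pm)$ and $\Sigma\vf=0$ on $\La\cap\Pi_\pm$, then $L_\pm\vf\in H^p_\pm$.
\item $D_\pm^{-1}L_\pm^{-1}$ is bounded and analytic in $\Pi_\pm$, and $\Sigma L_\pm^{-1}(\la)\xi=0$ for $\la\in\La\cap\Pi_\pm$, $\xi\in\C^n$.
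\item $|L_\pm(z)\xi|\asymp\|\xi\|_z$ for $z\in\overline{\C_\pm}\setminus\La$, $\xi\in\C^n$.
\end{enumerate}
Put
$$G=L_-L_+^{-1}.$$
The factor $1/B_-$ enters $G$ only through $B_+/B_-$, and similarly for $G^{-1}$. So by \eqref{Bd} both $G$ and $G^{-1}$ are bounded and analytic in $\Pi$. Morera's theorem now gives a continuation principle: if $u_\pm\in(z\pm i)H^p_\pm$ and $u_--Gu_+$ agrees on $\R$ with a function analytic in $\Pi$, then $u_\pm$ extends analytically to $\Pi_\pm$.

\begin{lem}\label{pairs}
The formulas $u_\pm=L_\pm\vF$ give a linear bijection between the generating functions and the pairs $u_\pm\in(z\pm i)H^p_\pm$ with $Gu_+=u_-$ on $\R$. Moreover, $F\in PW^p_E$ if and only if $u_+\in H^p_+$ and $u_-\in H^p_-$.
\end{lem}

\begin{proof}
Given $F$, apply (L1) to $\vF/(z\pm i)$, or to $\vF$ if $F\in PW^p_E$. Conversely, given a pair, the functions $L_\pm^{-1}u_\pm$ glue to an entire function $\vF$. By (L2), $\Sigma\vF=0$ on $\La$ and $D_\pm^{-1}\vF\in(z\pm i)H^p_\pm$. Choose $g\in PW_E^p$ with $\vg(0)=\vF(0)$. Then $(\vF-\vg)/z$ lies in the space \eqref{PW}, so $F=\Sigma\vF$ is a generating function. If $u_\pm\in H^p_\pm$, then $\vF$ itself lies in \eqref{PW}.
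\end{proof}

\begin{lem}\label{red}
A Carleson sequence $\La$ is complete interpolating for $PW^p_E$ if and only if
\begin{equation}\label{split}
L^p(\R;\C^n)=GH^p_+\dotplus H^p_-\qquad\text{(direct sum)}.
\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{pairs}, $\La$ is a uniqueness set if and only if $GH_+^p\cap H^p_-=\{0\}$. We show that all interpolation problems are solvable if and only if $GH^p_++H^p_-=L^p$.

Suppose that the sum is $L^p$, and let $(c_\la)$ satisfy \eqref{data}. By the Shapiro--Shields theorem there are $\vg_\pm\in D_\pm H^p(\Pi_\pm)$ with $\Sigma\vg_\pm(\la)=c_\la$ on $\La\cap\Pi_\pm$. (Only the first coordinate of $\vg_+$ and the last coordinate of $\vg_-$ are needed.) The function $L_-(\vg_+-\vg_-)$ is analytic in $\Pi$, and it lies in $L^p(\R)$ by \eqref{Schwarz}. Write it as $u_--Gu_+$ with $u_\pm\in H^p_\pm$. Then
$$\vf=\vg_++L_+^{-1}u_+=\vg_-+L_-^{-1}u_-$$
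lies in \eqref{PW}. Since $u_\pm$ extends to $\Pi_\pm$, (L2) gives $\Sigma\vf(\la)=c_\la$ for all $\la\in\La$.

Conversely, suppose that all interpolation problems are solvable. For $\varphi\in L^p$ put $r=P_-(G^{-1}P_+\varphi)$. Then $\varphi-Gr\in GH^p_++H^p_-$, so it is enough to decompose $Gr$. The identity $r=G^{-1}P_+\varphi-P_+(G^{-1}P_+\varphi)$ continues $r$ to the upper half of $\Pi$, and so $r\in H^p(\Pi)$. Hence $\vg=L_+^{-1}r\in H^p(\Pi)$, and $\Sigma\vg=0$ on $\La\cap\Pi$.

Put $\vg_\pm=\pm D_+P_\pm(D_+^{-1}\vg)$, so that $\vg=\vg_+-\vg_-$. The identity $P_\pm\psi=\psi-P_\mp\psi$ shows that $P_\pm$ maps $H^p(\Pi)$ into $H^p(\Pi_\pm)$. Also, $D_-^{-1}D_+$ is bounded in $\Pi_-$. Thus $\vg_\pm\in D_\pm H^p(\Pi_\pm)$.

The values $c_\la=\Sigma\vg_\pm(\la)$, $\la\in\La\cap\Pi_\pm$, are consistent on $\La\cap\Pi$. They satisfy \eqref{data}, as we see by using $\vg_+$ for $\Im\la\ge0$ and $\vg_-$ for $\Im\la<0$. Let $f\in PW^p_E$ interpolate them. By (L1),
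\[
Gr=L_-\vg=GL_+(\vg_+-\vf)-L_-(\vg_--\vf)\in GH^p_++H^p_-.\qedhere
\]
\end{proof}

The last lemma is the classical sufficient condition for the invertibility of a scalar Toeplitz operator.

\begin{lem}\label{scalar}
Let $N^p\in A_p$, and let $O^\pm$ be outer in $\C_\pm$ with $|O^\pm|\asymp N$ on $\R$. Then $L^p(\R)=(O^-/O^+)H^p_+\dotplus H^p_-$.
\end{lem}

\begin{proof}
The maps $\varphi\mapsto u_\pm=O^\pm P_\pm(\varphi/O^-)$ are bounded in $L^p$, and $\varphi=(O^-/O^+)u_++u_-$. If $\varphi/O^-$ is bounded with compact support, then $u_\pm$ is in the Smirnov class, hence in $H^p_\pm$. By density, $u_\pm\in H^p_\pm$ for all $\varphi$.

Now suppose that $u_\pm\in H^p_\pm$ and $q=u_+/O^+=u_-/O^-$. For $w\in\C_\mp$ the function $q/(t-w)$ is integrable, by \eqref{tail} for the dual weight. So it lies in $H^1_\pm$ and has integral zero. Thus the Cauchy transform of $q$ vanishes off $\R$, and $q=0$.
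\end{proof}

\section{Complete interpolating sequences on several intervals}

\subsection{Basic properties}
In this section $\La$ is complete interpolating for $PW^p_E$. By Lemmas \ref{carl} and \ref{red}, (a) and \eqref{split} hold. Both summands in \eqref{split} are closed, so the two associated projections are bounded.

\begin{lem}\label{matrix}
The generating functions form a space of dimension $n$. For any basis $F_1,\dots,F_n$, the matrix $\Phi_\pm=L_\pm(\vF_1,\dots,\vF_n)$ is analytic and invertible at every point of $\overline{\C_\pm}$. Moreover,
\begin{align}
\av{|\Phi_-\xi|}_z&\lesssim|\Phi_\pm(z)\xi|,&&z\in\C_\pm,\ \xi\in\C^n,\label{point}\\
\|\Phi_-P_+g\|_p&\lesssim\|\Phi_-g\|_p,&&g\in C_c(\R;\C^n).\label{hilb}
\end{align}
\end{lem}

\begin{proof}
Let $u_\pm$ be a pair from Lemma \ref{pairs}. Suppose that $u_+(z_0)=0$ with $z_0\in\overline{\C_+}$, or that $u_-(z_0)=0$ with $z_0\in\overline{\C_-}$. Then $u_\pm/(z-z_0)\in H^p_\pm$ for both signs, and the pair is zero by \eqref{split}. So all these evaluations are injective.

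Given $\xi\in\C^n$, write $\xi/(x+i)=Gv_+-v_-$ with $v_\pm\in H^p_\pm$. The pair $u_+=(z+i)v_+$, $u_-=\xi+(z+i)v_-$ has $u_-(-i)=\xi$. Hence the dimension is $n$, and the matrices $\Phi_\pm$ are invertible.

Let $u_\pm=\Phi_\pm\xi$. For real $t$, and for $z\in\C_+$ and $z\in\C_-$ respectively,
$$\frac{G(t)u_+(z)}{t-z}=\frac{u_-(t)}{t-z}-G(t)\frac{u_+(t)-u_+(z)}{t-z},\qquad
\frac{u_-(z)}{t-z}=G(t)\frac{u_+(t)}{t-z}-\frac{u_-(t)-u_-(z)}{t-z}.$$
These are decompositions as in \eqref{split}, and in both the first term is $u_-(t)/(t-z)$. Therefore $\|u_-/(t-z)\|_p\lesssim|y|^{1/p-1}|u_\pm(z)|$. Restricting to $|t-x|\le|y|$ and using H\"older's inequality, we get \eqref{point}.

Let $g$ be rational, with poles only at $\pm i$ and $g(\infty)=0$. Then $\Phi_-g=G\Phi_+P_+g+\Phi_-P_-g$ is a decomposition as in \eqref{split}, which gives the inequality in \eqref{hilb} for such $g$. For $g\in C_c$ choose such rational $g_m$ with $\sup_\R|x+i||g-g_m|\to0$. Then $\Phi_-g_m\to\Phi_-g$ in $L^p$ and $P_+g_m\to P_+g$ in $L^2$, and Fatou's lemma applies.
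\end{proof}

\subsection{Proof of Theorem \ref{main}: necessity}
Take any basis $F_1,\dots,F_n$ and put $S=\det(\vF_1,\dots,\vF_n)$. The function $\Delta_\pm=S\det L_\pm=\det\Phi_\pm$ is analytic and zero-free in $\overline{\C_\pm}$. Hence $S$ has simple zeros on $\La$ and no other zeros.

The function $\Delta_\pm$ is in the Smirnov class. For $y\ge1$, \eqref{point} gives
$$|\Phi_\pm(\pm iy)\xi|\gtrsim\frac1y\int_{-1}^1|\Phi_-\xi|\,dt\gtrsim\frac{|\xi|}y,$$
so $|\Delta_\pm(\pm iy)|\gtrsim y^{-n}$. Therefore $\Delta_\pm$ is outer. We have $S=e^{i\alpha z}B_+\Delta_+$ in $\C_+$ and $S=e^{i\beta z}B_-\Delta_-$ in $\C_-$, and Blaschke products have mean type zero. Krein's theorem now gives (b).

For $z\in\overline{\C_\pm}$ let $M^\pm_k(z)$ be the minimum of $|\Phi_\pm(z)\xi|$ over the vectors $\xi=(\xi_1,\dots,\xi_{k-1},1,0,\dots,0)$. By (L3), $M_k^\pm\asymp N_k$ for $k<n$. On $\R$ we have $M^-_1\cdots M_n^-=|\Delta_-|\asymp|S|/d$, so $M^-_n\asymp N_n$ too. Minimizing over $\xi$ in \eqref{point} gives $M^\pm_k(z)\gtrsim\av{M_k^-}_z$. This is (d).

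The minimizer $\xi(x)$ for $M^-_k(x)$ depends continuously on $x\in\R$. For a scalar $g\in C_c(\R)$, the coordinates of $P_+(g\xi)$ from the $k$-th on are $P_+g,0,\dots,0$. Hence by \eqref{hilb}
$$\|M_k^-P_+g\|_p\le\|\Phi_-P_+(g\xi)\|_p\lesssim\|\Phi_-g\xi\|_p=\|M^-_kg\|_p.$$
Thus $(M_k^-)^p\in A_p$, which is (c). The basis was arbitrary, so the last sentence of the theorem is proved as well. \qed

\subsection{Proof of Theorem \ref{conv}}
We need a compactness lemma, which will be used again in Section 5.

\begin{lem}\label{limits}
Let $n=p=2$, let $F\ne0$ be a generating function, $N(z)=\|\vF(z)\|_z$, and $x_m\in\R\setminus\La$. Then a subsequence of $\vF(x_m+z)/N(x_m)$ converges locally uniformly to a function $\vF_\infty$ such that
$$|F^j_\infty(z)|\lesssim(1+|z|)e^{h_{I_j}(y)}\quad(j=1,2),\qquad F_\infty=\Sigma\vF_\infty\not\equiv0.$$
\end{lem}

\begin{proof}
The set $\La+i$ is also complete interpolating. The function $F(z-i)$ generates it, and the corresponding function $N$ is comparable to $N(z-i)$. Applying (d) first to $\La+i$ and then to $\La$, we get
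$$N(x_m)\gtrsim\int_{x_m-1}^{x_m+1}N(t-i)\,dt\gtrsim\av{N}_{x_m+i}.$$
By \eqref{tail}, the functions $D_\pm^{-1}(z)\vF(x_m+z)/((z\pm i)N(x_m))$ are bounded in $H^2_\pm$. By subharmonicity the stated growth bound holds for $\vF(x_m+z)/N(x_m)$, uniformly in $m$, so a subsequence converges. By \eqref{Schwarz}, $N(x_m)\lesssim\max_{|z|\le1/4}|\vF(x_m+z)|$, and hence $\vF_\infty\not\equiv0$. Its coordinates have disjoint spectra, so their sum is not zero.
\end{proof}

Let $T$ be a Carleson sequence. We claim that
\begin{equation}\label{FN}
|F|\asymp N\,d_\La\,d_T\qquad\text{on }\R.
\end{equation}
Otherwise the ratio of the two sides tends to $0$ or $\infty$ along some sequence $x_m$. Apply Lemma \ref{limits}. Choose $\varepsilon>0$ so that $F_\infty\ne0$ on $|z|=\varepsilon$ and no disc of radius $\varepsilon$ contains two points of $\La$ or two points of $T$. Let $Q_m$ be the monic polynomial with the same zeros as $F(x_m+z)$ in $|z|<\varepsilon$. Then $|Q_m(0)|\asymp d_\La(x_m)d_T(x_m)$. The function $F(x_m+z)/(N(x_m)Q_m(z))$ has no zeros in this disc. For large $m$ its modulus is $\asymp1$ on the boundary, and hence at $0$. This contradiction proves \eqref{FN}.

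The Cartwright function $e^{i(b_1+a_2)z}F/S$ has zeros $T$ and diagram $I$. By \eqref{FN} and (c),
$$\big(|F/S|/d_T\big)^2\asymp\big(|S|/(d_\La N)\big)^{-2}\in A_2.$$
So (ii) follows from the one-interval criterion, that is, from Theorem \ref{main} with $n=1$. If the disjoint union $\La\cup T$ is a Carleson sequence, then $d_{\La\cup T}\asymp d_\La d_T$ on $\R$. Thus $(|F|/d_{\La\cup T})^2\asymp N^2\in A_2$, and (i) follows in the same way. \qed

\subsection{Proof of Theorem \ref{extra}: the bounds}\label{bounds}
By (c) and H\"older's inequality, $W=(|S|/d)^{2/n}=(N_1^2\cdots N_n^2)^{1/n}$ belongs to $A_2$. Let $f\in PW_{E^g}$ be nonzero and vanish on $\La$, and write $f=Su$. Since $\Delta_\pm$ is outer, the entire function $u$ is in the Smirnov class of both half-planes. Also $\int|u|^2W^n=\int|f/d|^2<\infty$ by \eqref{Schwarz}. With $q=2/(n+1)$, H\"older's inequality gives
$$\int_\R\Big|\frac{u(x)}{(x+i)^n}\Big|^qdx\le\Big(\int_\R|u|^2W^n\,dx\Big)^{\frac1{n+1}}\Big(\int_\R\frac{dx}{W(x)(1+x^2)}\Big)^{\frac n{n+1}}<\infty.$$
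So $u/(z\pm i)^n\in H^q_\pm$. By subharmonicity $u$ has polynomial growth, and hence it is a polynomial. Convergence of the integral forces $\deg u<(n-1)/2\le\lfloor n/2\rfloor$. This proves (1).

After division by $x+i$, each entry of the matrix $(\vF_1,\dots,\vF_n)$ lies in $L^2\cap L^\infty$. Hence $S/\prod_{j=1}^n(z-\la_j)\in PW_{E^g}$ for any distinct $\la_1,\dots,\la_n\in\La$. Fixing $n-1$ of these points and varying the last one, we obtain a biorthogonal system. This proves (2). \qed

\section{Sufficient conditions for completeness and interpolation}

\subsection{Proof of Theorem \ref{main}: sufficiency}
Assume (a)--(d). By Lemma \ref{red} it suffices to prove \eqref{split}. We use the following consequence of the corona theorem, known as Tolokonnikov's lemma \cite{Tol}: \emph{if $\eta$ is a bounded analytic $\C^m$-valued function in a half-plane and $\inf|\eta|>0$, then $Y\eta=(1,0,\dots,0)$ for some $Y\in GL_m(H^\infty)$.}

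For $k<n$ put $u_k^\pm=L_\pm\vF_k$. By Lemma \ref{pairs} these functions are in the Smirnov class, and $Gu_k^+=u_k^-$. Let $O_k^\pm$ be outer in $\C_\pm$ with modulus $N_k$ on $\R$. Since $\log N_k\in BMO$, its Poisson integral at $z$ is $\av{\log N_k}_z+O(1)$. By Jensen's inequality and (d),
\begin{equation}\label{corona}
|O_k^\pm(z)|\lesssim\av{N_k}_z\lesssim N_k(z),\qquad z\in\C_\pm\setminus\La.
\end{equation}

We claim that there are $X_\pm\in GL_n(H^\infty_\pm)$ such that
\begin{equation}\label{tri}
X_\pm u_k^\pm=(*,\dots,*,O_k^\pm,0,\dots,0),\qquad k<n,
\end{equation}
with $O_k^\pm$ in the $k$-th place. Suppose that $X_\pm$ has this property for all indices less than $k$; for $k=1$ take the identity. Then at each point the vectors $X_\pm u_j^\pm$, $j<k$, span $\C^{k-1}\times\{0\}$. Let $\eta$ consist of the last $n-k+1$ coordinates of $X_\pm u_k^\pm$. Its length is the distance from $X_\pm u_k^\pm$ to this span. By (L3) and \eqref{Nk}, $|\eta|\asymp N_k$ in $\C_\pm\setminus\La$ and almost everywhere on $\R$.

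The function $\eta/O_k^\pm$ is in the Smirnov class and has bounded boundary values, so it is bounded. By \eqref{corona} its length is bounded below. Take the matrix $Y$ given for it by Tolokonnikov's lemma, and replace $X_\pm$ by $\diag(\mathrm{Id}_{k-1},Y)X_\pm$. This gives \eqref{tri} for the index $k$ and does not change the earlier columns. The claim follows by induction.

Put $\widetilde G=X_-GX_+^{-1}$. Since $X_\pm H^p_\pm=H^p_\pm$, it is enough to prove \eqref{split} with $\widetilde G$ in place of $G$. We have $\widetilde GX_+u_k^+=X_-u_k^-$. So by \eqref{tri} the bounded matrix $\widetilde G$ is upper triangular, and $\widetilde G_{kk}=O_k^-/O_k^+$ for $k<n$.

It remains to find the last diagonal entry. On $\R$ we have $|S|\le N_1\cdots N_n$, so $S$ is in the Cartwright class by (c). The function $\Delta_\pm=S\det L_\pm$ is therefore of bounded type in $\C_\pm$. By (b) it is analytic and zero-free in $\overline{\C_\pm}$ and has mean type zero. Hence it is outer, and so is
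$$O_n^\pm=\frac{\Delta_\pm\det X_\pm}{O_1^\pm\cdots O_{n-1}^\pm}.$$
By \eqref{Bd}, $|O_n^\pm|\asymp N_n$ on $\R$. Since $\det G=\Delta_-/\Delta_+$, we get $\widetilde G_{nn}=O_n^-/O_n^+$.

Thus Lemma \ref{scalar} applies to every diagonal entry of $\widetilde G$. Working from the last row upwards, we see that for each $\varphi\in L^p$ the equation $\widetilde Gu_++u_-=\varphi$ has exactly one solution $u_\pm\in H^p_\pm$. \qed

\section{Examples}

In this section $p=2$.

\subsection{Bases not covered by Theorem A: proof of Theorem \ref{counter}}
We construct a basis with a bounded generating function $F$ whose diagram is too short. All generating functions independent of $F$ will be unbounded, and where they are large they inherit this defect.

\emph{Construction.} After a reflection we may assume that $|I_1|\le|I_2|$. Choose $w$ and positive integers $k>r$ with
$$\max(|I|,|E|)<w<|I|+|E|,\qquad rw=k|E|.$$
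Put $s=\min\{|I_1|,(w-|I|)/2\}$ and $c=b_1-s+w$. Then $[b_1-s,b_1]\subset I_1$, $[c-s,c]\subset I_2$, and $c<b_2$. If $s=|I_1|$, then $b_1-s=a_1$, and we put $\theta=0$. Otherwise $c-s=a_2$, and we put $\theta=1$.

Let $\kappa=(b_1-s-a_1)+(c-a_2)>0$ and $\sigma=s/k$. Choose a positive integer $\ell$ with $\tau=\kappa/\ell<\sigma$. Let $\chi$ be the primitive, vanishing at $-\infty$, of a real Schwartz function with integral $1$ and with spectrum in $\{|t|<\min(\tau,\sigma-\tau)\}$. Put
$$u(z)=1-\rho e^{i\sigma z}-\eta\chi(z)e^{i\tau z},\qquad v(z)=\overline{u(\bar z)},\qquad\Theta=\zeta e^{iwz/k}\,v/u.$$
Here $|\zeta|=1$, and the complex numbers $\rho\ne0$ and $\eta$ are so small that $|u-1|\le1/2$ for $y\ge-1$. These three parameters will be fixed below.

The function $\Theta$ is inner in $\C_+$, is divisible by $e^{i(w-s)z/k}$, and is bounded for $y\ge-1$. So on $\R$ its argument increases at a rate $\asymp1$. Take distinct $k$-th roots of unity $\omega_1,\dots,\omega_r$ and define
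$$S=e^{i\alpha z}\prod_{j=1}^r\big(\omega_ju-\zeta e^{iwz/k}v\big),\qquad F^-=e^{i(b_1-s)z}u^k,\qquad F^+=-\zeta^ke^{icz}v^k.$$
The zero set $\La$ of $S$ consists of the points where $\Theta\in\{\omega_1,\dots,\omega_r\}$. It is real and separated, and the zeros are simple. We have $|S|\asymp d$ on $\R$, and $|S(z)|\asymp e^{h_{E^g}(y)}$ for $|y|\ge1$. The function $F=F^-+F^+=F^-(1-\Theta^k)$ is a generating function for $\La$, and $N\lesssim1$ in $\C\setminus\La$.

Next, $|u|\asymp1$ in $\overline{\C_+}$ and $|v|\asymp1$ in $\overline{\C_-}$. For large $M$ the term $\rho e^{i\sigma z}$ dominates $u$ in $\{y\le-M\}$. Hence
\begin{equation}\label{dom}
\begin{aligned}
|F^-(z)|&\asymp e^{h_{I_1}(y)}&&\text{for }y\le-M,\text{ for }0\le y\le M,\text{ and, if }\theta=0,\text{ for }y\ge M;\\
|F^+(z)|&\asymp e^{h_{I_2}(y)}&&\text{for }-M\le y\le0\text{ and, if }\theta=1,\text{ for }y\ge M.
\end{aligned}
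\end{equation}
So $N\asymp1$, and $\La$ is complete interpolating by Theorem \ref{two}.

\emph{Choice of the parameters.} Consider
$$Q=\frac{S}{F^-F^+}=-\zeta^{-k}e^{-i\kappa z}(uv)^{-k}\prod_{j=1}^r\big(\omega_ju-\zeta e^{iwz/k}v\big).$$
Let $Q^\eta$ be the same expression with $\chi$ replaced by $1$. On the lines $y=0,\pm M$ the function $Q^\eta$ is almost periodic. On these lines $Q-Q^\eta\to0$ as $x\to+\infty$, and $Q-Q^0\to0$ as $x\to-\infty$. Let $\mu_y$ denote the mean value on the line at height $y$, and put
$$\mathcal M(\eta)=\mu_{-M}(Q^\eta)-\mu_0(Q^\eta)+\theta\mu_M(Q^\eta).$$
This does not depend on the large number $M$. We claim that the parameters can be chosen with $\mathcal M(\eta)\ne\mathcal M(0)$.

Indeed, $\zeta^k\mathcal M(\eta)$ is a polynomial in $\zeta$. Up to a fixed unimodular factor, its constant term is the same combination of the means of $e^{-i\kappa z}u^{r-k}v^{-k}$, with $\chi=1$. On each line expand $u^{r-k}$ and $v^{-k}$ in binomial series around the dominant terms.
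\begin{itemize}
\item For $y=-M$ all frequencies are at most $-\kappa$, so the mean is zero.
\item For $y=0$ the mean is a convergent power series in $\rho,\bar\rho,\eta,\bar\eta$. Since $\ell\tau=\kappa$, the monomial $\eta^\ell$ has coefficient $\binom{k-r+\ell-1}{\ell}\ne0$.
\item For $y=M$ the dominant terms of $u$ and $v$ are $1$ and $-\bar\rho e^{-i\sigma z}$, and only finitely many terms have total frequency zero. So the mean is a polynomial in $\rho,1/\bar\rho,\eta,\bar\eta$, and each of its monomials contains a negative power of $\bar\rho$.
\end{itemize}
Thus the monomial $\eta^\ell$ does not cancel. For some small $\rho\neq0$ and $\eta$, the polynomial $\zeta^k(\mathcal M(\eta)-\mathcal M(0))$ is therefore nonzero. We fix $\zeta$ on the unit circle outside its zeros.

\emph{The other generating functions are unbounded.} Let $\widetilde F$ be a generating function independent of $F$. By Theorem \ref{main} we may normalize it so that
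\begin{equation}\label{bez}
F^-\widetilde F^+-F^+\widetilde F^-=S.
\end{equation}
Suppose that $\widetilde F^+$ and $\widetilde F^-$ are bounded on $\R$. Then $Q=g^+-g^-$, where $g^\pm=\widetilde F^\pm/F^\pm$ is bounded and analytic in the regions listed for $F^\pm$ in \eqref{dom}.

For a function $g$ bounded on the line at height $y$, let $g_y$ be the weak-$*$ limit of $x\mapsto g(Rx+iy)$ as $R\to\infty$. We take the finitely many limits needed along one sequence. By Cauchy's theorem on rectangles, $g^+_{-M}=g^+_0$ and $g_0^-=g^-_M$. Therefore
$$Q_{-M}-Q_0+\theta Q_M=-g^-_{-M}+(1-\theta)g^-_M+\theta g^+_M\in H^\infty_-+H^\infty_+,$$
because the spaces $H^\infty_\pm$ are weak-$*$ closed and dilation invariant. The left-hand side equals $\mathcal M(\eta)$ for $x>0$ and $\mathcal M(0)$ for $x<0$. So $\sgn x\in H^\infty_-+H^\infty_+$. This is impossible, since the conjugate function of $\sgn x$ is unbounded.

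\emph{Failure of (i) and (ii).} By the previous step we can choose real $x_m\notin\La$ with $|\widetilde{\vF}(x_m)|\to\infty$. Apply Lemma \ref{limits} to $\widetilde F$. We may also assume that $\vF(x_m+z)\to\vF_\infty$ and $S(x_m+z)\to S_\infty$. The normalizing factors for $\widetilde F$ tend to infinity, so \eqref{bez} gives $F_\infty^-\widetilde F^+_\infty=F^+_\infty\widetilde F_\infty^-$. By \eqref{dom}, $|\widetilde F^+_\infty(z)|\lesssim(1+|z|)e^{c|y|}$ for $y\le-M$. Consequently
\begin{equation}\label{short}
|\widetilde F_\infty(z)|\lesssim(1+|z|)e^{h_{J'}(y)},\qquad|(\widetilde F_\infty/S_\infty)(z)|\lesssim(1+|z|)e^{h_{I'}(y)},
\end{equation}
where $J'=[a_1,c]$ is shorter than $J$, and $I'=[-a_2,c-\beta]$ is shorter than $I$. Here the quotient is entire, and for $|y|<1$ its bound follows from the Phragm\'en--Lindel\"of principle. For nonzero multiples of $F$ the bounds \eqref{short} hold without passing to a limit, with $x_m=0$.

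Suppose that (ii) holds for the generating function under consideration. Multiply $\widetilde F_\infty/S_\infty$ by a Schwartz function with a suitably placed short spectrum. We get a nonzero $f\in PW_I$ with $|f(z)|\lesssim(1+|z|)^{-2}e^{h_I(y)}$. It vanishes at every limit point of the sets $T-x_m$. By (ii) and translation invariance,
$$\|f\|_2^2\lesssim\sum_{t\in T-x_m}|f(t)|^2(1+|\Im t|)e^{-2h_I(\Im t)}.$$
The terms are $O((1+|t|)^{-3})$ and $T$ is separated, so the right-hand side tends to zero. This is a contradiction. The same argument with $\widetilde F_\infty$, $J$ and $\La\cup T$ excludes (i). \qed

\subsection{``Extra point'' effect: sharpness in Theorem \ref{extra}}
We combine bases for the separate intervals by placing them on distant horizontal lines.

\begin{lem}\label{stack}
Let $\Gamma_j\subset\R$ be complete interpolating for $PW_{I_j}$, $1\le j\le n$. Then $\La=\bigcup_j(\Gamma_j-ijM)$ is complete interpolating for $PW_E$ for all large $M$.
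\end{lem}

\begin{proof}
Let $c_j=(b_j+a_{j+1})/2$ and $\ell_j(t)=jt-c_1-\dots-c_{j-1}$. Since $\ell_{j+1}-\ell_j=t-c_j$, there is $\varepsilon>0$ with $\ell_j\le\ell_k-\varepsilon$ on $I_k$ for all $j\ne k$. Write $f\in PW_E$ as
$$f(z)=\sum_k\int_{I_k}\psi(t)e^{-M\ell_k(t)}e^{itz}\,dt,\qquad\psi\in L^2(E).$$
For $\gamma\in\Gamma_j$,
$$e^{M\ell_j(0)}f(\gamma-ijM)=\sum_k\int_{I_k}\psi(t)e^{M(\ell_j(t)-\ell_k(t))}e^{it\gamma}\,dt.$$
The terms with $k=j$ define an isomorphism of $L^2(E)$ onto $\bigoplus_j\ell^2(\Gamma_j)$ that does not depend on $M$. Since each $\Gamma_j$ is separated, the other terms define an operator of norm $O(e^{-\varepsilon M})$.
\end{proof}

Fix $\delta$ with $\frac{n-1}{4n}<\delta<\frac14$. Let $\omega:\R\to[-1,1]$ be a step function whose jumps form a finite or lacunary sequence. By Kadets' $1/4$ theorem \cite{Kad}, the set
$$\Gamma_j=\Big\{t+\frac{2\pi\delta}{|I_j|}\,\omega(t):\ t\in\frac{2\pi}{|I_j|}\Z\Big\}$$
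is complete interpolating for $PW_{I_j}$. Let $H_j$ be its function from (b). Take $\La$ from Lemma \ref{stack}, so that $S(z)=\prod_jH_j(z+ijM)$.

Compare the canonical product of $\Gamma_j$ with $\sin(|I_j|z/2)$ on the line $\Im z=jM$. Moving a zero $t\neq0$ by $\varepsilon=2\pi\delta\omega(t)/|I_j|$ changes $\log|1-z/t|$ by
$$\varepsilon\operatorname{Re}\Big(\frac1{t-z}-\frac1t\Big)+O\big(|t-z|^{-2}+t^{-2}\big).$$
The error terms have a bounded sum. The main terms form a Riemann sum, which differs from the integral by $O(1)$ because the jumps of $\omega$ are lacunary. Summing over $j$, we obtain
\begin{equation}\label{logS}
\log|S(x)|=n\delta\int_\R\omega(t)\Big(\frac{t-x}{1+(t-x)^2}-\frac t{1+t^2}\Big)dt+O(1),\qquad x\in\R.
\end{equation}

First take $\omega=\sgn$. Then $|S(x)|\asymp(1+|x|)^{-2n\delta}$. Since $2n\delta>(n-1)/2$, we have $PS\in PW_{E^g}$ for every polynomial $P$ of degree $\lfloor n/2\rfloor-1$. So the number in (1) cannot be lowered.

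Now let $r_1=2$, $R_m=r_m^{m+1}$ and $r_{m+1}=2R_m$. Take $\omega=-1$ on the intervals $[r_m,R_m]$ and $\omega=1$ elsewhere. The kernel in \eqref{logS} has integral zero, so we may replace $\omega$ by $\omega-1$. For $x=R_m$ the $m$-th interval contributes $4\log R_m-2\log r_m+O(1)$ to the integral. The earlier intervals contribute positive amounts, and the later ones $O(1)$ in total. Hence
$$|S(R_m)|\ge R_m^{4n\delta-o(1)},\qquad\text{where }4n\delta>n-1.$$

Suppose that removing some $n-2$ points from $\La$ leaves a minimal system in $L^2(E^g)$. Then some nonzero $f\in PW_{E^g}$ vanishes at all but $n-1$ points of $\La$. So $Pf=Su$, where $P$ is a polynomial of degree $n-1$ and $u\not\equiv0$ is entire. The argument of Section \ref{bounds}, with $(x+i)^{2n-1}$ in place of $(x+i)^n$, shows that $u$ is a polynomial. Since $f$ is bounded on $\R$, we get $|S(x)|\lesssim|x|^{n-1}$ for large $x$. This contradicts the estimate at $R_m$, so the number in (2) cannot be lowered either. \qed

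\end{document}
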